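\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\newtheorem*{conj}{Conjecture}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\s}{{\sf S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Min}{\mathscr{M}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Self-extensions and central characters]{{\bf A short proof that irreducible modules over symmetric groups have no self-extensions in odd characteristic}}
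\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Morotti proved that, in odd characteristic, the composition factors of Specht modules labelled by $p$-separated partitions have no non-trivial self-extensions. We give a short proof which uses only Jucys--Murphy elements and the classical branching rules. It applies to every irreducible module of a symmetric group, and so proves the Kleshchev--Martin conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $\F$ of characteristic $p>0$. As in \cite{J}, we write $S^\al$ for the Specht module of the symmetric group $\s_n$ attached to a partition $\al$ of $n$, and $D^\la$ for the irreducible $\F\s_n$-module attached to a $p$-regular partition $\la$ of $n$. The following statement is usually named after Kleshchev and Martin.

\begin{conj}
In odd characteristic, every extension of an irreducible $\F\s_n$-module by itself splits.
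\end{conj}

Kleshchev and Sheth \cite{KS} verified this for $D^\la$ when $\la$ has fewer than $p$ parts. For irreducible Specht modules and $p\geq5$ it follows from work of Kleshchev and Nakano \cite{KN}. Geranios, Kleshchev and Morotti \cite{GKM} strengthened both results, and settled RoCK blocks and blocks of weight at most $7$. Morotti \cite{M} then treated the $p$-separated partitions, a class defined by a condition on the abacus which we shall not need.

\begin{MainTheorem}[Morotti]\label{thma}
Suppose that $p\geq3$. Then $\Ext^1_{\s_n}(D,D)=0$ for every composition factor $D$ of a Specht module labelled by a $p$-separated partition of $n$.
\end{MainTheorem}

The proof in \cite{M} moves $D$ into a RoCK block and applies \cite[Theorem A]{GKM}. That theorem rests on a study of extensions over zigzag Schur algebras, and on the Morita equivalence between these algebras and RoCK blocks due to Evseev and Kleshchev \cite{EK}. The proof given here needs none of this. It uses only the textbook facts from \cite{K} stated in Section~\ref{sback}, and no result of \cite{GKM} or \cite{M}. It also makes no use of the hypothesis on $D$, so we obtain Theorem~\ref{thma} as a special case of the full conjecture.

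\begin{MainTheorem}\label{thmb}
Suppose that $p\geq3$. Then $\Ext^1_{\s_n}(D,D)=0$ for every $n$ and every irreducible $\F\s_n$-module $D$.
\end{MainTheorem}

The other two main theorems of \cite{M} give necessary conditions for the existence of a non-split self-extension, and so become vacuous for $p\geq3$. One of them is also stated for $p=2$, a case about which we make no claim.

The idea is to record how the centre of $\F\s_n$ acts on a self-extension. This gives one invariant $\ga_i$ for each residue $i$. In a minimal counterexample exactly one $\ga_i$ is non-zero. One may think of the differences $\ga_i-\ga_{i+1}$ as labels on the $p$ runners of the abacus. Just two labels are then non-zero, so for $p\geq3$ some runner has label zero. Such a runner can always be exchanged with a neighbour, and the labels travel with the runners. We move it around the abacus until it meets a runner with a non-zero label and the same number of beads. Exchanging these two runners changes the labels but not the module, which is absurd.

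Several ingredients come from earlier work. Exchanging runners goes back to Scopes \cite{S}. The reflections of \S\ref{ssrefl} and the weight formula \eqref{Ewt} were applied to self-extensions in \cite{GKM}. The closest precursor of Lemma~\ref{Lres} is the theorem of \cite{M} that the normal nodes of a smallest counterexample all have one residue. Lemma~\ref{Lbiane} is Biane's description \cite{B} of Kerov's transition measure. Our use of it in Lemma~\ref{Lgamma} adapts to the dual numbers the comparison of bubbles with minimal polynomials in Heisenberg categorification, see \cite{BSW}. What we add is the invariant $(\ga_i)$, its two properties proved in Section~\ref{scentral}, and the deduction of Theorem~\ref{thmb} in Section~\ref{sminimal}.

\section{Background}\label{sback}

From now on $p\geq3$ and $I:=\Z/p\Z\subseteq\F$. All modules are finite dimensional.

\subsection{Jucys--Murphy elements}

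The elements $L_k:=\sum_{j<k}(j,k)$ commute with each other, $L_k$ centralises $\s_{k-1}$, and the eigenvalues of $L_k$ on any module lie in $I$. The coefficients of
\[C_n(u):=(u-L_1)\cdots(u-L_n)\]
are central in $\F\s_n$. On $D=D^\la$ this polynomial acts as $C_D(u):=\prod_{i\in I}(u-i)^{c_i}$, where $c_i=c_i(D)$ counts the nodes of residue $i$ in $\la$. The $p$-weight of $\la$ is the non-negative integer
\[\wt(D)=c_0-\frac12\sum_{i\in I}(c_i-c_{i+1})^2.\]
For these facts see \cite[\S\S2.1, 11.1, 11.2]{K}.

Let $\pi_n:\F\s_{n+1}\to\F\s_n$ be the linear map which fixes the elements of $\s_n$ and kills all other permutations. It is a homomorphism of $\F\s_n$-bimodules. We include a proof of the following known identity of Laurent series in $u^{-1}$, cf.\ \cite{B}.

\begin{lemma}\label{Lbiane}
For all $n\geq0$,
\[\pi_n\big((u-L_{n+1})^{-1}\big)=\frac{C_n(u)^2}{u\,C_n(u-1)\,C_n(u+1)}.\]
\end{lemma}

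\begin{proof}
For $n=0$ both sides are $u^{-1}$. For $n\geq1$ put $s:=(n,n+1)$, $A:=(u-L_n)^{-1}$ and $B:=(u-L_{n+1})^{-1}$. The relation $L_{n+1}s=sL_n+1$ gives $Bs=sA+AB$, and so
\[B=sAs+ABs=sAs+AsA+A^2B.\]
Now $\pi_n(sAs)=\pi_{n-1}(A)$ and $\pi_n(AsA)=0$. Hence
\[\pi_n(B)=(1-A^2)^{-1}\pi_{n-1}(A)=\frac{(u-L_n)^2}{(u-1-L_n)(u+1-L_n)}\,\pi_{n-1}(A),\]
and we conclude by induction.
\end{proof}

\subsection{Branching rules}

Let $M$ be an $\F\s_n$-module and $i\in I$. The $\F\s_{n-r}$-module $e_i^rM$ is the simultaneous generalised $i$-eigenspace of $L_{n-r+1},\dots,L_n$ on $M$; it is zero if $r>n$. The $\F\s_{n+r}$-module $f_i^rM$ is the simultaneous generalised $i$-eigenspace of the commuting endomorphisms
\[X_k:a\otimes m\mapsto aL_{n+k}\otimes m\qquad(1\leq k\leq r)\]
of $\F\s_{n+r}\otimes_{\F\s_n}M$. These functors are the powers of $e_i:=e_i^1$ and $f_i:=f_i^1$. Restriction to $\s_{n-1}$ is $\bigoplus_i e_i$, and induction to $\s_{n+1}$ is $\bigoplus_i f_i$. For irreducible $D$ put
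\[\eps_i(D):=\max\{r\mid e_i^rD\neq0\},\qquad\phi_i(D):=\max\{r\mid f_i^rD\neq0\}.\]

The next lemma is contained in \cite[Lemmas 8.2.2, 8.5.8 and Theorems 8.3.2, 11.2.10, 11.2.11]{K}; see also \cite{CR}.

\begin{lemma}\label{Lbranch}
There are exact, biadjoint functors $e_i^{(r)}$, $f_i^{(r)}$ and isomorphisms of functors $e_i^r\cong(e_i^{(r)})^{\oplus r!}$, $f_i^r\cong(f_i^{(r)})^{\oplus r!}$. For irreducible $D$ the following hold.
\begin{enumerate}
\item The modules $e_i^{(\eps_i(D))}D$ and $f_i^{(\phi_i(D))}D$ are irreducible.
\item If $\phi_i(D)>0$, then the socle $D'$ of $f_iD$ is irreducible and $\phi_i(D')=\phi_i(D)-1$.
\item $\phi_i(D)-\eps_i(D)=\de_{i,0}+c_{i-1}-2c_i+c_{i+1}$.
\end{enumerate}
\end{lemma}

The functors $e_i^{(r)}$ and $f_i^{(r)}$ change $c_i$ by $-r$ and $r$ respectively, and fix the other $c_j$. By (iii), changing $c_i$ by $m$ changes the weight by $m(\phi_i(D)-\eps_i(D)-m)$. Therefore
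\begin{equation}\label{Ewt}
\wt\big(e_i^{(\eps_i(D))}D\big)=\wt\big(f_i^{(\phi_i(D))}D\big)=\wt(D)-\eps_i(D)\phi_i(D).
\end{equation}

\subsection{Degenerate affine Hecke algebras}

Let $H_n=\F[x_1,\dots,x_n]\otimes\F\s_n$ be the degenerate affine Hecke algebra. Every $\F\s_n$-module $M$ is an $H_n$-module with $x_k$ acting as $L_k$, and $e_i^rM$ is stable under the parabolic subalgebra $H_{n-r}\otimes H_r$. The \emph{residue sequences} of a module are the simultaneous eigenvalues of $(x_1,\dots,x_n)$, counted with algebraic multiplicity. We need two facts from \cite[Chapters 3, 4]{K}.

\begin{lemma}\label{Lhecke}
Let $i\in I$ and $1\leq r\leq n$.
\begin{enumerate}
\item The quotient of $H_r$ by the ideal generated by the coefficients of the polynomial $\prod_{k=1}^r(u-x_k)-(u-i)^r$ is a full matrix algebra over $\F$.
\item Let $N$ be an $H_{n-r}\otimes H_r$-module. The residue sequences of $H_n\otimes_{H_{n-r}\otimes H_r}N$ are obtained from those of $N$ by shuffling the first $n-r$ entries with the last $r$ entries in all $\binom nr$ ways.
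\end{enumerate}
\end{lemma}

Part (ii) is the Shuffle Lemma. Part (i) restates the irreducibility of the Kato module $L(i^r)$: this is a module of dimension $r!$ over the quotient, which has dimension $(r!)^2$.

\subsection{Self-extensions and reflections}\label{ssrefl}

By a \emph{self-extension} $V$ of $D$ we mean an exact sequence $0\to D\to V\to D\to0$, split or not, with $D$ irreducible. Letting $t$ act as the composite $V\to D\to V$ makes $V$ a free module over
\[R:=\F[t]/(t^2).\]
By functoriality, $R$ also acts on the images of $V$ under the functors above.

If $\eps_i(D)\phi_i(D)=0$, we define the \emph{reflection}
\[\si_iV:=\begin{cases}
f_i^{(\phi_i(D))}V&\text{if }\eps_i(D)=0,\\
e_i^{(\eps_i(D))}V&\text{if }\phi_i(D)=0.
\end{cases}\]
In particular $\si_iV=V$ if $\eps_i(D)=\phi_i(D)=0$. By Lemma~\ref{Lbranch} and \eqref{Ewt}, $\si_iV$ is a self-extension of an irreducible module $E$ with
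\[\wt(E)=\wt(D),\qquad\eps_i(E)=\phi_i(D),\qquad\phi_i(E)=\eps_i(D).\]
The following is a form of \cite[Lemma 2.22]{GKM}.

\begin{lemma}\label{Linv}
If $\eps_i(D)\phi_i(D)=0$, then $V\cong\si_i\si_iV$ as $R\s_n$-modules. In particular, if $V$ is non-split then so is $\si_iV$.
\end{lemma}

\begin{proof}
Suppose that $\eps_i(D)=0$ and put $r:=\phi_i(D)$. The unit of adjunction $D\to e_i^{(r)}f_i^{(r)}D$ is a non-zero map between irreducible modules, hence an isomorphism. By the five lemma so is the unit $V\to e_i^{(r)}f_i^{(r)}V$, and it commutes with $t$ by naturality. The case $\phi_i(D)=0$ is the same, using the other adjunction.
\end{proof}

\section{Central characters of self-extensions}\label{scentral}

Let $V$ be a self-extension of the irreducible $\F\s_n$-module $D$. If a central element $a\in\F\s_n$ acts on $D$ as the scalar $a_0$, then $a-a_0$ acts on $V$ as a scalar multiple of $t$, by Schur's lemma. So $C_n(u)$ acts on $V$ as a monic polynomial $C_V(u)\in R[u]$ congruent to $C_D(u)$ modulo $t$. Expanding $C_V/C_D$ in partial fractions, we get
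\begin{equation}\label{Egamma}
C_V(u)=C_D(u)\Big(1+t\sum_{i\in I}\ga_i^V(u-i)\Big)
\end{equation}
for unique $\ga_i^V=\ga_i^V(z)\in z^{-1}\F[z^{-1}]$. Here and below we compute in the subring $\F(u)\oplus t\F(u)$ of $R((u^{-1}))$, in which monic polynomials are invertible.

If $V$ splits, then every $\ga_i^V$ is zero. Our first lemma gives a partial converse.

\begin{lemma}\label{Lres}
Let $i\in I$, $r:=\eps_i(D)$ and $U:=e_i^{(r)}V$, a self-extension of $E:=e_i^{(r)}D$.
\begin{enumerate}
\item The quotient $Q:=C_V/C_U$ lies in $R[u]$, and $\ga_j^V=\ga_j^U$ for all $j\neq i$.
\item If $U$ splits and $V$ does not, then $\ga_i^V\neq0$, while $\ga_j^V=0$ for all $j\neq i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $r\geq1$. On $M:=e_i^rV\cong U^{\oplus r!}$ the polynomials $C_n(u)$ and $C_{n-r}(u)$ act as $C_V(u)$ and $C_U(u)$. So $(u-L_{n-r+1})\cdots(u-L_n)$ acts as $Q(u)$. Since $R$ acts faithfully on $M$, it follows that $Q$ is a polynomial. On the other hand \eqref{Egamma} gives
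\[Q(u)=(u-i)^r\Big(1+t\sum_{j\in I}\big(\ga_j^V(u-j)-\ga_j^U(u-j)\big)\Big).\]
As this has no pole at any $j\neq i$, we obtain (i).

Now let $U$ be split. By (i), $\ga_j^V=0$ for $j\neq i$. We assume that also $\ga_i^V=0$, so that $Q(u)=(u-i)^r$, and show that $V$ splits.

Consider the action of $H_{n-r}\otimes H_r$ on $M$. The first factor acts through $\End_\F(E)$, because $U\cong E\oplus E$. The second acts through the matrix algebra of Lemma~\ref{Lhecke}(i), because $Q(u)=(u-i)^r$. Hence $M$ is semisimple, and it has a submodule $N$ which the surjection $V\to D$ maps isomorphically onto $e_i^rD$. The submodule $V':=H_nN$ of $V$ then maps onto $D$.

Since $e_i^{r+1}D=0$, each residue sequence of $N$ has the form $(\mathbf a,i^r)$, where $\mathbf a$ does not end in $i$. Only the trivial shuffle of $\mathbf a$ with $i^r$ ends in $i^r$. As $V'$ is a quotient of $H_n\otimes_{H_{n-r}\otimes H_r}N$, Lemma~\ref{Lhecke}(ii) gives
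\[\dim e_i^rV'\leq\dim N<\dim e_i^rV.\]
So $V'\neq V$. As $V$ has length two, $V'$ maps isomorphically onto $D$, and $V$ splits.
\end{proof}

Next we determine the effect of a reflection on the $\ga_j$. Note that the case $\eps_i(D)=\phi_i(D)=0$ is allowed.

\begin{lemma}\label{Lgamma}
Suppose that $\eps_i(D)\phi_i(D)=0$ and let $W:=\si_iV$. Then $\ga_j^W=\ga_j^V$ for $j\neq i$, and
\[\ga_i^W+\ga_i^V=\ga_{i-1}^V+\ga_{i+1}^V.\]
\end{lemma}

\begin{proof}
By Lemma~\ref{Linv} the statement is symmetric in $V$ and $W$, so we may assume that $\eps_i(D)=0$. Put $r:=\phi_i(D)$. Then $W=f_i^{(r)}V$ and $V\cong e_i^{(r)}W$. Lemma~\ref{Lres}(i), applied to $W$, gives the first assertion and shows that $Q:=C_W/C_V\in R[u]$.

We claim that $Q(X_1)$ kills $f_iV$. If $r=0$ then $f_iV=0$, so let $r\geq1$. Since $C_{n+r}(u)$ has central coefficients, in $\F\s_{n+r}\otimes_{\F\s_n}V$ we have
\[C_{n+r}(u)(a\otimes v)=aC_{n+r}(u)\otimes v=C_V(u)(u-X_1)\cdots(u-X_r)(a\otimes v).\]
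Thus $Q(u)=(u-X_1)\cdots(u-X_r)$ on $f_i^rV\cong W^{\oplus r!}$, and so $Q(X_1)$ kills $f_i^rV$. By exactness, the submodule $K:=Q(X_1)f_iV$ of $f_iV$ satisfies $f_i^{r-1}K=0$. But $f_iV$ is an extension of $f_iD$ by itself, so each of its irreducible submodules $D'$ embeds in $f_iD$, and $f_i^{r-1}D'\neq0$ by Lemma~\ref{Lbranch}(ii). Hence $K=0$, as claimed.

For large $m$, the polynomial $P(u):=Q(u)\prod_{j\neq i}(u-j)^m$ therefore satisfies $P(X_1)=0$ on the whole of $\F\s_{n+1}\otimes_{\F\s_n}V=\bigoplus_jf_jV$. On this module
\[P(u)(u-X_1)^{-1}=\big(P(u)-P(X_1)\big)(u-X_1)^{-1}\]
is then a polynomial in $u$. Precompose it with $v\mapsto1\otimes v$ and postcompose it with $a\otimes v\mapsto\pi_n(a)v$. Both maps are $R$-linear, so Lemma~\ref{Lbiane} yields
\[\frac{P(u)\,C_V(u)^2}{u\,C_V(u-1)\,C_V(u+1)}\in R[u].\]
Consequently, if we define $h_0,h_1\in\F(u)$ by
\[\frac{C_W(u)\,C_V(u)}{u\,C_V(u-1)\,C_V(u+1)}=h_0(u)\big(1+t\,h_1(u)\big),\]
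then $h_0h_1$ has no pole at $u=i$. The order of vanishing of $h_0$ at $i$ is
\[(c_i+r)+c_i-\de_{i,0}-c_{i-1}-c_{i+1},\]
which is $0$ by Lemma~\ref{Lbranch}(iii). So $h_1$ has no pole at $i$. By \eqref{Egamma}, its principal part at $i$, written in the variable $z=u-i$, is $\ga_i^W+\ga_i^V-\ga_{i-1}^V-\ga_{i+1}^V$.
\end{proof}

\section{Self-extensions of minimal weight}\label{sminimal}

Suppose that Theorem~\ref{thmb} fails. Among the irreducible modules of all symmetric groups which have a non-split self-extension, let $w$ be the least weight that occurs. Let $\Min$ be the class of all non-split self-extensions of irreducible modules of weight $w$.

For a self-extension $V\in\Min$ of $D$ and $k\in\Z$ put
\[d_k:=c_k(D)-c_{k+1}(D)-\lfloor k/p\rfloor,\qquad g_k:=\ga_k^V-\ga_{k+1}^V.\]
Indices of $c$, $\ga$, $\eps$, $\phi$, $e$ and $\si$ are read modulo $p$. In the picture of the introduction, $d_k$ is the normalised number of beads on a runner and $g_k$ is its label. The definitions and Lemma~\ref{Lbranch}(iii) give
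\begin{equation}\label{Ed}
d_{k+p}=d_k-1,\qquad g_{k+p}=g_k,\qquad d_{k-1}-d_k=\phi_k(D)-\eps_k(D).
\end{equation}

\begin{lemma}\label{Lswap}
Let $V\in\Min$ and $k\in\Z$, and suppose that $g_{k-1}=0$ or $g_k=0$.
\begin{enumerate}
\item The reflection $\si_kV$ is defined and lies in $\Min$. Its sequence $(d_l,g_l)_{l\in\Z}$ is obtained from that of $V$ by exchanging the terms in positions $l-1$ and $l$, for all $l\equiv k\pmod p$.
\item If $d_{k-1}=d_k$, then $g_{k-1}=g_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\eps_k(D)\phi_k(D)>0$, then $e_k^{(\eps_k(D))}V$ splits, by \eqref{Ewt} and the minimality of $w$. Lemma~\ref{Lres}(ii) then gives $g_k=-g_{k-1}=\ga_k^V\neq0$, contrary to the hypothesis. So $\si_kV$ is defined. It has weight $w$, and lies in $\Min$ by Lemma~\ref{Linv}.

By \eqref{Ed} and Lemma~\ref{Lgamma}, passing from $V$ to $\si_kV$ adds $d_{k-1}-d_k$ to $c_k$ and $g_{k-1}-g_k$ to $\ga_k$, and does not change $c_j$ or $\ga_j$ for the other residues $j$. This proves (i).

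If $d_{k-1}=d_k$, then $\eps_k(D)$ and $\phi_k(D)$ are equal by \eqref{Ed}, and hence both zero. So $\si_kV=V$, and (ii) follows from (i).
\end{proof}

\begin{proof}[Proof of Theorems \ref{thma} and \ref{thmb}]
It suffices to prove Theorem~\ref{thmb}. Consider the triples $(V,x,y)$ with $V\in\Min$ and $x,y\in\Z$ such that
\begin{equation}\label{Etriple}
d_x=d_y,\qquad g_x=0,\qquad g_y\neq0.
\end{equation}

We first show that such a triple exists. Take $V\in\Min$, a self-extension of an $\F\s_n$-module $D$, with $n$ as small as possible. Then $n\geq1$, so $\eps_i(D)>0$ for some $i$. The self-extension $e_i^{(\eps_i(D))}V$ splits, since it belongs to a smaller symmetric group and has weight at most $w$ by \eqref{Ewt}. By Lemma~\ref{Lres}(ii), $\ga_j^V\neq0$ exactly when $j\equiv i\pmod p$. Hence $g_i\neq0$ and, \emph{because $p\geq3$},
\[g_{i+1}=\ga_{i+1}^V-\ga_{i+2}^V=0.\]
Put $x:=i+1$. By \eqref{Ed}, $d_y$ takes every integer value as $y$ runs over $i+p\Z$, so one such $y$ satisfies \eqref{Etriple}.

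Now choose a triple satisfying \eqref{Etriple} with $|x-y|$ minimal. As $g$ is $p$-periodic, $x\not\equiv y\pmod p$. Let $x'=x\pm1$ be the neighbour of $x$ in the direction of $y$, and write $\{x,x'\}=\{k-1,k\}$. Since $g_x=0$, Lemma~\ref{Lswap} applies to $V$ and $k$.

By Lemma~\ref{Lswap}(ii) we have $x'\neq y$. The exchange in Lemma~\ref{Lswap}(i) moves position $x$ to $x'$, one step towards $y$. It moves $y$ one step towards $x$ if $y\equiv x'\pmod p$, and fixes $y$ otherwise. Call the resulting position $y'$. Then $(\si_kV,x',y')$ satisfies \eqref{Etriple} and $|x'-y'|<|x-y|$, a contradiction.
\end{proof}

\end{document}
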